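\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
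\newcommand{\kfield}{\Bbbk}
\newcommand{\Ombar}{\overline{\Omega}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}

\begin{document}

\title{A projective variety with a non-recursive pseudo-effective cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The big line bundles on a projective variety are the lattice points of an open convex cone. We show that this cone can encode the halting problem. Over every algebraically closed field, we construct a single smooth projective variety on which neither the big line bundles nor the pseudo-effective line bundles form a recursive set. We also show that bigness of the anticanonical bundle is undecidable for split projective bundles over a fixed variety with trivial canonical bundle. Our proofs represent a computation as a limit vector of a reflection group, which acts birationally on a complete intersection in a product of quadrics.
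\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent The pseudo-effective cone of a smooth projective variety can be polyhedral, round or fractal. Fix such a variety once and for all. Is there always an algorithm, adapted to this one variety, which recognises the lattice points of the cone, or of its interior?

\subsection{Results} Our first main result shows that the answer is no. We work over an algebraically closed field $\kfield$ of any characteristic.

\begin{customthm}{A}[Theorem~\ref{thm: main}] \label{thm: A}
There exist a smooth projective variety $Y$ and a homomorphism $L \colon \Z^r \to \Pic Y$ with the following property. For every recursively enumerable set $\mathcal{S} \subseteq \N$ there are computable maps $d,d' \colon \N \to \Z^r$ such that:
\begin{enumerate}
\item $L(d(n))$ is big if and only if $n \in \mathcal{S}$;
\item $L(d'(n))$ is pseudo-effective if and only if $n \notin \mathcal{S}$;
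\item provided $\kfield$ is not algebraic over a finite field, some positive power of $L(d(n))$ has a nonzero section if and only if $n \in \mathcal{S}$.
\end{enumerate}
In particular, the subsets of $\Z^r$ defined by these properties are not recursive.
\end{customthm}

The variety is not part of the input. An algorithm may therefore be supplied with any finite amount of information about $Y$, such as its N\'eron--Severi group and intersection form, and it will still fail. The difficulty lies in the shape of one convex cone. One consequence is that, on this fixed variety, the first power of a big line bundle to have a section is not bounded by any computable function (Corollary~\ref{cor: no bound}).

Our second main result concerns the anticanonical bundle.

\begin{customthm}{B}[Theorem~\ref{thm: anticanonical}] \label{thm: B}
There exist a smooth projective variety $Z$ with trivial canonical bundle, and a finitely generated subgroup of $\Pic Z$, such that no algorithm decides, given $N_0,\ldots,N_{65}$ in this subgroup, whether
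\[ \PP_Z(N_0 \oplus \cdots \oplus N_{65}) \]
has big anticanonical bundle.
\end{customthm}

The proofs have four steps. In Section~\ref{sec: CY} we realise a large class of reflection groups, of arbitrary signature, as symmetries of big cones. In Section~\ref{sec: machines} we turn a program into a machine which walks on a finite tree and reads its own output. In Section~\ref{sec: linear} we convert this machine into a reflection group acting on $\R^4 \otimes \R^4$. The run on input $n$ becomes a limit vector of the form $g_n v \otimes v$. Here $v$ records the entire infinite computation, while $g_n$ is an integer matrix which records only the input.

Such a vector is a point where the pseudo-effective cone touches a copy of the cone of positive semidefinite matrices. We use four programs which differ only after the halting state is reached, so that halting is detected by whether the four points of contact coincide. In Section~\ref{sec: bundles} we express this through line bundles on toric variety bundles.

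\subsection{Context} Yasuda \cite{Yasuda} studies positivity of line bundles from an algorithmic viewpoint. He shows that ampleness on a smooth projective variety over $\overline{\Q}$ is decidable, and that the nef and pseudo-effective cones can be approximated to any precision once the Picard number is known. He leaves open whether bigness, nefness and pseudo-effectivity are decidable. Theorem~\ref{thm: A} shows that for bigness and pseudo-effectivity there is no algorithm, even one which is allowed to depend on the variety. We do not settle the case of nefness.

Cantat and Oguiso \cite{CO} identify the movable cone of a Wehler variety with the Tits cone of a universal Coxeter group, and Y\'a\~nez \cite{Yanez} treats other complete intersections in products of projective spaces. The varieties of Section~\ref{sec: CY} are modelled on theirs. The use of split projective bundles and abelian varieties to convert convex geometry into line bundles goes back to Cutkosky \cite{Cutkosky}, and was developed for toric bundles by Nakayama \cite[Chapter~IV]{Nakayama}.

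Our machine solves a form of the infinite Post correspondence problem \cite{Ruohonen}. The correspondence problem has been used to prove undecidability for self-affine sets \cite{Dube} and for volume polynomials of convex sets \cite{HeineShephard}, and its analogue for free groups was recently shown to be undecidable \cite{Carvalho}. We do not use these results, because we need an additional sign condition. Storing an integer in a conjugating element follows Aanderaa and Cohen \cite{AC}, and making a machine injective by having it write down its history follows Bennett \cite{Bennett}. The sign of a triple of lines is a standard tool in pseudo-Riemannian hyperbolic geometry \cite{DGK}, and our limit vectors are a variant of the limit roots of \cite{HLR}.

\subsection{Conventions} Varieties are irreducible. We usually write Picard groups additively, and extend homomorphisms to them $\R$-linearly without comment. Projective bundles parametrise quotients. For real symmetric matrices, $S \succ 0$ means positive definite and $S \succeq 0$ means positive semidefinite.

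\section{Reflection groups and big cones} \label{sec: CY}

\noindent We attach a variety to a graph, and describe some supporting hyperplanes of its big cone.

\subsection{Complete intersections in products of quadrics} Fix a finite connected graph without loops, with vertex set $I$ and with $m_{ij}$ edges between distinct vertices $i$ and $j$. Assume that every vertex has degree
\[ d_i = \sum_{j \neq i} m_{ij} \geq 2.\]

\begin{construction} \label{con: X} For $i \in I$ let $Q_i$ be a smooth quadric of dimension $d_i$, in the space of lines of a vector space $F_i$ of dimension $d_i+2$. Let $H_i$ be the pullback of its hyperplane class to $\prod_{i} Q_i$. For each edge $e$, with endpoints $i$ and $j$, choose a general bilinear form $f_e$ on $F_i \times F_j$. Define
\[ X = \{ f_e = 0 \text{ for all edges } e \} \subseteq \prod_{i \in I} Q_i. \]
\end{construction}

\begin{theorem} \label{thm: X} The scheme $X$ is a smooth projective variety with trivial canonical bundle. For each $i \in I$ there is an open subset $X^\circ \subseteq X$, with complement of codimension at least two, and an involution $\iota_i$ of $X^\circ$ such that
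\begin{equation} \label{eqn: involution}
\iota_i^\star H_i = -H_i + 2\sum_{j \neq i} m_{ij}H_j, \qquad \iota_i^\star H_j = H_j \quad (j \neq i).
\end{equation}
\end{theorem}

\begin{proof} \emph{Irreducibility.} Impose the equations one at a time. Suppose that the locus $X'$ obtained so far is irreducible of the expected dimension, and let $i$ be an endpoint of the next edge. The class of $X'$ is a product of factors $H_k+H_l$, one for each edge already used. From each factor select an endpoint other than $i$. The resulting monomial, multiplied by $H_i^2$, has degree at most $d_k$ in every $H_k$, and so is a nonzero effective class. All other terms are effective, so $H_i^2 \cdot X' \neq 0$. Hence the linear system containing the next equation maps $X'$ onto a variety of dimension at least two. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jouanolou}, a general member cuts out an irreducible divisor on $X'$.

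\emph{Smoothness.} Suppose that $\sum_{e \in J} c_e\, df_e=0$ at a point of $X$, where $J$ is a nonempty set of edges and every $c_e \neq 0$. This condition involves only the image $x$ of the point in the product of those $Q_i$ with $i$ an endpoint of an edge in $J$. Let $\delta$ be the dimension of this product. A bilinear form can have any $1$-jet at a given point of $Q_i \times Q_j$. So for fixed $x$ and $(c_e)$, the equations
\[ f_e(x)=0 \quad (e \in J), \qquad \sum_{e \in J} c_e\, df_e(x)=0 \]
impose $|J|+\delta$ independent linear conditions on the forms. The pairs $(x,[c])$ depend on only $\delta+|J|-1$ parameters, so for general forms there is no such relation. Thus $X$ is smooth, and by adjunction $K_X = -\sum_i d_iH_i + \sum_i d_iH_i = 0$.

\emph{Involutions.} Fix $i$. Write $F=F_i$, $d=d_i$ and $D=\sum_{j \neq i} m_{ij}H_j$. Let $\varphi$ be the equation of $Q_i$ and $\psi$ its polar form. At a point of $X$ with $i$th coordinate $[v]$, the edges at $i$ give $d$ linear forms on $F$ which vanish at $v$. Their wedge product defines a section $\Pi$ of
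\[ \wedge^d F^\vee \otimes \OO(D) \cong \wedge^2 F \otimes \OO(D). \]
It vanishes where the forms are dependent. Elsewhere $\Pi = v \wedge w$, where $v,w$ is a basis of their common kernel. Contracting $\Pi$ with an element of $F^\vee$ and applying $\varphi$ gives a quadratic form on $F^\vee$, that is, a section $\Theta$ of $\Sym^2 F \otimes \OO(2D)$. Since $\varphi(v)=0$ we have
\[ \Theta = \varphi(w)v^2 - \psi(v,w)vw = v\cdot v', \qquad v' = \varphi(w)v-\psi(v,w)w. \]
So $\Theta$ lies in the subbundle of multiples of $v$, and $v'$ is a section of $F \otimes \OO(2D-H_i)$. Note that $v'$ lies in the common kernel, and that $\varphi(v')=0$.

Let $X^\circ = \{\Theta \neq 0\}$, and let $\iota_i$ replace $[v]$ by $[v']$. The section $\Theta$ depends only on the other coordinates, and $\iota_i$ exchanges its two linear factors. Therefore $\iota_i$ is an involution of $X^\circ$ satisfying \eqref{eqn: involution}.

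It remains to bound the complement. Fix a point of $\prod_j Q_j$ and let the $f_e$ range over all forms vanishing there. The $d$ linear forms on the $(d+1)$-dimensional space $F/\kfield v$ are then arbitrary. They are dependent in codimension two. When they are independent, their kernel is an arbitrary point $[w] \in \PP^d$, and $\Theta=0$ if and only if $\psi(v,w)=\varphi(w)=0$. This also has codimension two, since $Q_i$ is smooth. So $\{\Theta=0\}$ has codimension at least two in the universal family, and hence in a general $X$.
\end{proof}

\subsection{Root bases} Let $V_\Z$ be a lattice of rank at least two with a nondegenerate symmetric bilinear form $B$, and let $V=V_\Z \otimes \R$.

\begin{definition} \label{def: root basis} A \textbf{root basis} is a finite family $(r_i)_{i \in I}$ in $V_\Z$, not necessarily linearly independent, such that:
\begin{itemize}
\item $B(r_i,r_i)=1$, and $m_{ij} = -B(r_i,r_j)$ is a nonnegative integer for $i \neq j$;
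\item the graph defined by the $m_{ij}$ is connected, and all its degrees are at least two;
\item the orthogonal complement of the $r_i$ is negative definite.
\end{itemize}
\end{definition}

Given a root basis, let $W$ be the group generated by the reflections $s_i(\mu)=\mu-2B(\mu,r_i)r_i$, and let $X$ be the variety of Construction~\ref{con: X}. Define
\[ \lambda \colon V_\Z \to \Pic X, \qquad \lambda(\mu) = -\sum_{i \in I} B(\mu,r_i)H_i, \]
and consider the open convex cone
\[ \Omega = \{ \mu \in V \mid \lambda(\mu) \text{ is big} \}.\]
If $B(\mu,r_i)<0$ for all $i$ then $\lambda(\mu)$ is ample, so $\mu \in \Omega$. This applies to $\mu=\sum_j r_j$, for which $B(\mu,r_i)=1-d_i$. Since $\Omega$ is nonempty, its closure $\Ombar$ is the set of $\mu$ for which $\lambda(\mu)$ is pseudo-effective.

\begin{lemma} \label{lem: invariant} The cone $\Omega$ is $W$-invariant, and the subspace $\Ombar \cap (-\Ombar)$ contains no nonzero isotropic vector.
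\end{lemma}

\begin{proof} For $\mu \in V_\Z$, formula \eqref{eqn: involution} gives the following identity on $X^\circ$:
\[ \lambda(s_i\mu) = \lambda(\mu) + 2B(\mu,r_i)\Big(H_i - \sum_{j \neq i} m_{ij}H_j\Big) = \iota_i^\star \lambda(\mu). \]
Sections of line bundles extend from $X^\circ$ to $X$, so $\lambda(\mu)$ and $\lambda(s_i\mu)$ have the same volume. Therefore $s_i$ preserves the rational points of $\Omega$, and hence $\Omega$ itself.

It follows that $K=\Ombar \cap (-\Ombar)$ is $W$-invariant. Suppose that $\eta \in K$ and $B(\eta,r_i) \neq 0$. Then $r_i \in K$, because it is a multiple of $s_i\eta-\eta$. The graph is connected, so repeating the argument shows that $K$ contains every $r_j$. Then $-\lambda(\sum_j r_j)$ is pseudo-effective, which is impossible because it is anti-ample. So $K$ is orthogonal to every $r_i$, and is negative definite.
\end{proof}

\subsection{Limit vectors} Fix any norm on the endomorphisms of $V$.

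\begin{definition} A nonzero $\xi \in V$ is a \textbf{limit vector} if there is a sequence $\gamma_k \in W$ such that $\gamma_k/\|\gamma_k\|$ converges to an endomorphism with image $\R\xi$.
\end{definition}

\begin{proposition} \label{prop: limit} Let $\zeta \in \Omega$, and let $\xi,\xi'$ be limit vectors with
\[ B(\xi,\zeta)<0, \qquad B(\xi',\zeta)<0, \qquad B(\xi,\xi')<0. \]
Then $\xi \in \Ombar$, and $B(\mu,\xi)<0$ for all $\mu \in \Omega$.
\end{proposition}

\begin{proof} Let $\Phi$ be the limit of $\gamma_k/\|\gamma_k\|$ defining $\xi$, and write $\Phi(\mu)=B(\mu,\eta)\xi$ with $\eta \neq 0$. Its adjoint with respect to $B$ is
\[ \Phi^\dag = \lim_k \gamma_k^{-1}/\|\gamma_k\|, \qquad \Phi^\dag(\mu)=B(\mu,\xi)\eta. \]
Both $\Phi$ and $\Phi^\dag$ map $\Omega$ into $\Ombar$. The product $\Phi\Phi^\dag$ is a limit of scalars and has rank at most one, so it is zero. Hence $B(\eta,\eta)=0$.

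If $B(\cdot,\xi)$ had a zero on the open set $\Omega$, it would take both signs there. Applying $\Phi^\dag$ would give $\pm\eta \in \Ombar$, contradicting Lemma~\ref{lem: invariant}. So $B(\cdot,\xi)$ has constant sign on $\Omega$, and evaluating at $\zeta$ shows that it is negative. The same argument applies to $\xi'$.

Finally, $\Phi$ does not vanish identically on $\Omega$, so one of $\pm\xi$ belongs to $\Ombar$. It cannot be $-\xi$, because $B(-\xi,\xi')>0$ and $B(\cdot,\xi') \leq 0$ on $\Ombar$.
\end{proof}

\section{Machines on trees} \label{sec: machines}

\noindent We simulate a program by a walk on a finite tree. Closed walks on a tree with mirrors are products of reflections, and this will link the simulation to Section~\ref{sec: CY}.

\subsection{Programs} A \textbf{program} operates on a positive integer $n$. It has finitely many states, including a starting state $s_0$ and a halting state $h$. Each state $s \neq h$ carries one of the following instructions, where $p$ is an odd positive integer:
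\begin{itemize}
\item[(M)] multiply $n$ by $p$ and go to the state $s'$;
\item[(D)] divide $n$ by $p$ and go to the state $s'$;
\item[(T)] go to the state $s'$ if $p$ divides $n$, and to the state $s''$ otherwise.
\end{itemize}
We require that (D) is only ever reached when $p$ divides $n$.

Every register machine can be simulated by a program, by storing its registers as the exponents of distinct odd primes \cite[Chapters~11 and~14]{Minsky}. Fix a program simulating a universal register machine, and let $\Hcal$ be the set of inputs on which it reaches $h$. Then every recursively enumerable set is the preimage of $\Hcal$ under a computable map.

We modify this program in four ways. Add states $f_1,\ldots,f_4$, where $f_i$ has the instruction ``multiply by $1$ and go to $f_i$''. For $j \in \{1,2,3,4\}$, the \textbf{$j$th program} is obtained by giving $h$ the instruction ``multiply by $1$ and go to $f_j$''. These four programs run forever on every input.

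\subsection{Words} The \textbf{main letters} are $\sa,\sbb,\sm,\sy,\sz$ and a letter $\se_s$ for each state $s$. The \textbf{auxiliary letters} are
\[ \circ, \qquad \mathsf{c}_1,\mathsf{c}_2,\mathsf{c}_3, \qquad \mathsf{d}_1,\mathsf{d}_2,\mathsf{d}_3. \]
The letters $\mathsf{d}_i$ are \textbf{black}, and all other letters are \textbf{white}. Let $G$ be the group generated by the letters, with the relations $\alpha^2=1$ for every letter $\alpha$. A word is reduced if consecutive letters are distinct, and $u^{-1}$ denotes the reverse of the word $u$.

The \textbf{main part} of a word is obtained by deleting its auxiliary letters. If the main part is reduced, then the word can be reduced by treating each block of auxiliary letters separately, so that no main letter is cancelled. In particular, an infinite word whose main part is infinite and reduced has a well-defined infinite reduced form. The reduced forms of its prefixes converge to it letter by letter.

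\subsection{The machine} We consider a finite tree with root $o$, together with finitely many \textbf{mirrors}, each attached to a vertex. A \textbf{transition} is an edge or a mirror. A \textbf{walk} is a sequence of transitions, each incident to the current vertex: an edge moves us to its other endpoint, and a mirror leaves us where we are.

Each transition will have an input letter, and an output word which is a palindrome of odd length. A walk \textbf{reads} the concatenation of its inputs and \textbf{writes} the concatenation of its outputs. Distinct transitions at a vertex will have distinct inputs, so a walk is determined by its starting vertex and the word it reads.

\begin{construction} \label{con: machine} Fix $j$. For a state $s$ of the $j$th program, put $p_s=1$ if its instruction is (M), and $p_s=p$ if it is (D) or (T). The vertices are the root $o$, a vertex $o_s$ for each state $s$, and a vertex $(s,r)$ for each $r \in \Z/p_s$. The notation $\alpha \mid \pi$ indicates a transition with input $\alpha$ and \textbf{payload} $\pi$. The transitions are as follows.
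\begin{enumerate}
\item At $o$ and at every $o_s$, mirrors $\sa \mid \sa$ and $\sbb \mid \sbb$ and $\sz \mid \sy$.
\item At $o_s$, a mirror $\sm \mid \se_s$.
\item An edge $\se_s \mid \sm$ between $o$ and $o_s$, and an edge $\sy \mid \sz$ between $o_s$ and $(s,0)$.
\item For each set $\{r,-r\}$, a transition with input $\sa$ between $(s,r)$ and $(s,-r)$. For each set $\{r,1-r\}$, a transition with input $\sbb$ between $(s,r)$ and $(s,1-r)$. These are mirrors when the two vertices coincide. The payloads depend on the instruction:
\begin{itemize}
\item for (M) the two mirrors are $\sa \mid \sa$ and $\sbb \mid (\sbb\sa)^{p-1}\sbb$;
\item for (D) the two mirrors are $\sa \mid \sa$ and $\sbb \mid \sbb$, and the edges have payload $\circ$;
\item for (T) each payload equals the input.
\end{itemize}
\item At $(s,r)$, a mirror $\sm \mid \se_{s^+}$, where $s^+$ is the next state named by the instruction when $n \equiv r \bmod p_s$.
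\item At every vertex, a mirror $\alpha \mid \circ$ for each auxiliary letter $\alpha$.
\item At $o$, a \textbf{spare mirror} $t_\ast$ labelled $\sm \mid \sm$.
\end{enumerate}
Since $p_s$ is odd, (4) contributes $p_s-1$ edges for each $s$. They connect the vertices $(s,r)$, because reading $\sa\sbb$ leads from $(s,r)$ to $(s,r+1)$. So we do obtain a tree.

Now assign to each transition $t$ a \textbf{code} $\kappa_t$. This is a reduced word in the $\mathsf{d}_i$ if the input of $t$ is white, and a reduced word in the $\mathsf{c}_i$ if the input is black. We choose the codes to be distinct and of the same length. If $t$ has payload $\pi_t$, its output is the palindrome
\[ \kappa_t\, \pi_t\, \kappa_t^{-1}. \]
We use the same codes for all $j$. The four machines then differ only in the payload of the mirror with input $\sm$ at $(h,0)$.
\end{construction}

\subsection{Runs} For a state $s$ and a positive integer $n$, define the words
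\[ R(s,n) = \sz\,(\sa\sbb)^n\,\se_s\,(\sbb\sa)^n\,\sz\,\sm, \qquad R'(s,n) = \sy\,(\sa\sbb)^n\,\sm\,(\sbb\sa)^n\,\sy\,\se_s. \]

\begin{lemma} \label{lem: rounds} Suppose that one step of the program takes $(s,n)$ to $(s^+,n^+)$.
\begin{enumerate}
\item A word with main part $R(s,n)$ is read by a walk from $o$ to $o_s$, which writes a word with main part $R'(s,n)$.
\item A word with main part $R'(s,n)$ is read by a walk from $o_s$ to $o$, which writes a word with main part $R(s^+,n^+)$.
\end{enumerate}
\end{lemma}

\begin{proof} Auxiliary letters are read by mirrors which write no main letters, so we may ignore them. In (1), the letter $\se_s$ moves us from $o$ to $o_s$ and all other letters are read by mirrors. The payloads spell $R'(s,n)$.

In (2), the first $\sy$ moves us to $(s,0)$ and has payload $\sz$. The word $(\sa\sbb)^n$ then leads to $(s,n \bmod p_s)$, and the main part of what is written is $(\sa\sbb)^{n^+}$. This is clear for (M) and (T). For (D), each factor $(\sa\sbb)^p$ is read by a closed walk which uses the mirror $\sa \mid \sa$ once and then the mirror $\sbb \mid \sbb$ once. Next, $\sm$ is read with payload $\se_{s^+}$. The word $(\sbb\sa)^n$ retraces our steps to $(s,0)$, giving $(\sbb\sa)^{n^+}$. Finally $\sy\,\se_s$ leads to $o$, with payloads $\sz$ and $\sm$.
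\end{proof}

\begin{definition} \label{def: stream} Fix an input $n$ and put $x_0=R(s_0,n)$. Start the $j$th machine at $o$ and let it read $x_0,x_1,x_2,\ldots$ in turn, where $x_{k+1}$ is the word written while reading $x_k$. The \textbf{stream} is the infinite word
\[ w_j = x_1x_2x_3\cdots \]
\end{definition}

This is well-defined by Lemma~\ref{lem: rounds}. By construction, for every $k$ there is a closed walk at $o$ which
\begin{equation} \label{eqn: closed walk}
\text{reads } x_0x_1\cdots x_{2k-1} \quad \text{and writes } x_1x_2\cdots x_{2k}.
\end{equation}
The main part of $x_0w_j$ consists of words of type $R$ and $R'$ in alternation, so it is infinite and reduced.

\begin{lemma} \label{lem: streams} If $n \notin \Hcal$ then the four streams coincide. If $n \in \Hcal$ then there is a finite word $u$, independent of $j$, such that $w_j$ begins with $u\,\se_{f_j}$.
\end{lemma}

\begin{proof} The four walks agree until they first use the mirror with input $\sm$ at $(h,0)$. This mirror is used if and only if $n \in \Hcal$. Its code is independent of $j$, and its payload is $\se_{f_j}$.
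\end{proof}

\section{Computations as limit vectors} \label{sec: linear}

\noindent We represent letters by integer matrices, and attach a root basis to each of the four machines. Let $E=\Z^4$, with standard basis $e_1,\ldots,e_4$ and bilinear form
\[ \langle x,y \rangle = x_1y_1+x_2y_2-x_3y_3-x_4y_4. \]
Let $V_\Z=E \otimes E$, with the form $B(x \otimes y,x' \otimes y')=\langle x,x'\rangle\langle y,y'\rangle$. We write $\R\PP^3$ for the space of lines in $E \otimes \R$, with its usual metric. The \textbf{sign} of three lines $[x],[y],[z]$ is the sign of
\[ \langle x,y\rangle \langle y,z\rangle \langle z,x\rangle. \]
It is independent of the choice of generators, and is invariant under isometries of the form.

\subsection{Ping-pong} Let $\theta=\operatorname{diag}(1,1,-1,-1) \in \operatorname{O}(E)$.

\begin{lemma} \label{lem: ping pong} For every letter $\alpha$ one can choose a closed ball $U_\alpha \subseteq \R\PP^3$ and an isometry $T_\alpha \in \operatorname{O}(E)$ such that, writing $\theta_\alpha=T_\alpha\theta T_\alpha^{-1}$, the following hold.
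\begin{enumerate}
\item Three lines taken from the balls of three distinct letters have sign $+1$ if the majority of these letters are white, and sign $-1$ otherwise.
\item Four lines taken from the balls of four distinct white letters span $E \otimes \R$.
\item We have $[T_\alpha e_i] \in U_\alpha$ for all $i$.
\item For $\beta \neq \alpha$, the map $\theta_\alpha$ sends $U_\beta$ into $U_\alpha$ and is $\tfrac12$-Lipschitz on $U_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof} For integers $b>a\geq 2$ the vector $\nu(a,b)=(ab+1,\,a-b,\,ab-1,\,a+b)$ has nonzero coordinates, and
\[ \langle \nu(a,b),\nu(a',b')\rangle = 2(a-a')(b-b'). \]
Assign to the white letters vectors $\nu(k,k^2)$ for distinct $k \geq 2$. Let $M$ exceed all these $k^2$, and assign $\nu(M+i,3M-i)$ to $\mathsf{d}_i$. Call the resulting isotropic vectors $\nu_\alpha$. Two of them pair negatively if both letters are black, and positively otherwise. Four white vectors are independent by the Vandermonde determinant. So (1) and (2) hold for small balls $U_\alpha$ centred at $[\nu_\alpha]$.

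Write $\nu=\nu_\alpha$, and choose $z \in E$ with $\langle z,\nu\rangle=0$ and $\langle z,z\rangle \neq 0$. Consider the Eichler transformation
\[ T_N(x) = x+2N\langle x,\nu\rangle z-2N\langle x,z\rangle \nu-2N^2\langle z,z\rangle\langle x,\nu\rangle \nu, \]
an isometry with inverse $T_{-N}$. As $N \to \infty$, both $N^{-2}T_{\pm N}$ converge to a nonzero multiple of $x \mapsto \langle x,\nu\rangle\nu$. So does $N^{-4}T_N\theta T_{-N}$, because $\langle \theta\nu,\nu\rangle>0$. The function $\langle \cdot,\nu\rangle$ is nonzero at each $e_i$, and has no zero on $U_\beta$ for $\beta \neq \alpha$. Near these sets the induced maps of $\R\PP^3$ therefore converge, together with their derivatives, to the constant map $[\nu]$. Take $T_\alpha=T_N$ for large $N$.
\end{proof}

Let $\rho \colon G \to \operatorname{O}(E)$ be the homomorphism with $\rho(\alpha)=\theta_\alpha$. For a nonempty word, define
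\[ U(\alpha_1\cdots\alpha_k) = \rho(\alpha_1\cdots\alpha_{k-1})\,U_{\alpha_k}. \]
We have $U(uw)=\rho(u)U(w)$, and $U(w)$ is unchanged by cancellations in $w$ which do not involve its last letter. By Lemma~\ref{lem: ping pong}(4), if $w$ is reduced then
\begin{equation} \label{eqn: nested} U(w) \subseteq U(w') \quad \text{for every nonempty prefix $w'$ of $w$,} \end{equation}
and the diameter of $U(w)$ tends to zero with the length of $w$. An infinite reduced word $w$ thus determines a line $\ell(w)$, the intersection of the $U(w')$ over its prefixes. If $w$ has infinite reduced main part, we define $\ell(w)$ using its reduced form.

\begin{lemma} \label{lem: rank one} Let $u_k$ be reduced words converging letter by letter to an infinite reduced word $w$. Then every accumulation point of $\rho(u_k)/\|\rho(u_k)\|$ has image $\ell(w)$.
\end{lemma}

\begin{proof} Pass to a subsequence with limit $\Phi \neq 0$, along which the last letter of $u_k$ is constant. Let $\beta$ be a different letter. By \eqref{eqn: nested}, the sets $\rho(u_k)U_\beta=U(u_k\beta)$ shrink to $\ell(w)$. So $\Phi$ maps a nonempty open subset of $E \otimes \R$ into the line $\ell(w)$, and the claim follows by linearity.
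\end{proof}

\subsection{Clusters} Let $t$ be a mirror, and consider the path from $o$ to the vertex of $t$. Let $\operatorname{in}(t)$ be the word read along this path, followed by the input of $t$. Let $\operatorname{out}(t)$ be the word written along this path, followed by the output of $t$ up to and including its central letter.

\begin{definition} The \textbf{cluster} of $t$ is the set
\[ C(t) = \{ x \otimes y \mid [x] \in U(\operatorname{in}(t)),\ [y] \in U(\operatorname{out}(t)) \} \subseteq V. \]
\end{definition}

The next lemma is the reason for the colours and the codes.

\begin{lemma} \label{lem: negative} If $\mu_1,\mu_2,\mu_3$ belong to the clusters of three distinct mirrors, then
\[ B(\mu_1,\mu_2)\,B(\mu_2,\mu_3)\,B(\mu_3,\mu_1)<0. \]
\end{lemma}

\begin{proof} We first extend Lemma~\ref{lem: ping pong}(1) to codes. Let $\kappa_1,\kappa_2,\kappa_3$ be distinct codes. We claim that three lines taken from the $U(\kappa_i)$ have sign $+1$ if the majority of the codes are white, and $-1$ otherwise. If the first letters are distinct, this follows from \eqref{eqn: nested}.

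Otherwise let $u$ be the longest word which is a prefix of two of the codes, say $\kappa_1$ and $\kappa_2$. It is a nonempty proper prefix, and has the majority colour. The reduced forms of the $u^{-1}\kappa_i$ retain their last letters, and begin with three distinct letters of that colour. Indeed, if $u$ is also a prefix of $\kappa_3$ then these letters are distinct by maximality. If it is not, then the third reduced form begins with the last letter of $u$, which the other two do not. Applying $\rho(u)^{-1}$ proves the claim.

Now let $t_1,t_2,t_3$ be the mirrors, and write $\mu_i=x_i \otimes y_i$. Regard the mirrors as additional leaves of the tree. There is a vertex from which the paths to these three leaves begin with three distinct transitions $\tau_1,\tau_2,\tau_3$. If we use this vertex in place of $o$ to define $\operatorname{in}(t_i)$ and $\operatorname{out}(t_i)$, then the sets $U(\operatorname{in}(t_i))$ move by a common isometry, and so do the sets $U(\operatorname{out}(t_i))$. This is because crossing an edge twice in succession reads and writes words which cancel. So we may make this change.

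Consecutive transitions along each path are distinct, so they have distinct inputs. Thus $\operatorname{in}(t_i)$ is reduced and begins with the input of $\tau_i$. They also have distinct codes of equal length, so in $\operatorname{out}(t_i)$ no factor $\kappa_\tau^{-1}\kappa_{\tau'}$ cancels completely. Thus the reduced form of $\operatorname{out}(t_i)$ begins with $\kappa_{\tau_i}$ and retains its last letter.

It follows that the sign of the $[x_i]$ is given by the majority colour of the inputs of the $\tau_i$, and the sign of the $[y_i]$ by the majority colour of their codes. These colours are opposite, so the product of the two signs is $-1$.
\end{proof}

\subsection{The root basis of a machine} Fix an integral vector $\zeta \in C(t_\ast)$, the same for all four machines. By Lemma~\ref{lem: negative}, it is not orthogonal to any vector in another cluster.

\begin{construction} \label{con: roots} Let $t \neq t_\ast$ be a mirror, and write $\operatorname{in}(t)=u\alpha$ and $\operatorname{out}(t)=u'\beta$ with $\alpha,\beta$ letters. The \textbf{roots of $t$} are the eight vectors
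\[ \pm\, \rho(u)T_\alpha e_i \otimes \rho(u')T_\beta e_k, \qquad \langle e_i,e_i\rangle=\langle e_k,e_k\rangle. \]
They belong to $C(t)$ by Lemma~\ref{lem: ping pong}(3). We choose the sign of each root $r$ so that $B(r,\zeta)<0$.
\end{construction}

The roots of one mirror are orthonormal. Their orthogonal complement is negative definite, since $B$ has signature $(8,8)$. For roots $r,r'$ of different mirrors, applying Lemma~\ref{lem: negative} to $r,r',\zeta$ gives $B(r,r')<0$. So the roots of all the mirrors $t \neq t_\ast$ form a root basis.

For the $j$th machine, denote the associated objects of Section~\ref{sec: CY} by $W_j$, $X_j$, $\lambda_j$ and $\Omega_j$. Note that $\zeta \in \Omega_j$.

\begin{lemma} \label{lem: walks} If a closed walk at $o$ in the $j$th machine avoids $t_\ast$, reads $w$ and writes $w'$, then one of $\pm\rho(w) \otimes \rho(w')$ belongs to $W_j$.
\end{lemma}

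\begin{proof} The vectors $e_i \otimes e_k$ in Construction~\ref{con: roots} span the $(+1)$-eigenspace of $\theta \otimes \theta$. So the product of the reflections in the roots of $t$ is
\[ -\rho(u\alpha u^{-1}) \otimes \rho(u'\beta u'^{-1}). \]
This proves the claim for the walk which goes from $o$ to $t$, uses $t$, and returns. Any closed walk becomes a concatenation of such walks after inserting and deleting pairs of successive crossings of an edge. This does not change the elements of $G$ which are read and written.
\end{proof}

\subsection{Points of contact} We now obtain the statement on which the rest of the paper depends.

\begin{theorem} \label{thm: contact} There is a computable sequence $g_n \in \operatorname{O}(E)$ with the following property. For every $n$ there are nonzero vectors $v_1,\ldots,v_4 \in E \otimes \R$ such that, writing $\xi_j=g_nv_j \otimes v_j$:
\begin{enumerate}
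\item $\xi_j \in \Ombar_j$, and $B(\mu,\xi_j)\leq 0$ for all $\mu \in \Ombar_j$;
\item if $n \notin \Hcal$ then $v_1=v_2=v_3=v_4$;
\item if $n \in \Hcal$ then $v_1,\ldots,v_4$ is a basis.
\end{enumerate}
\end{theorem}

\begin{proof} Let $t_1$ be the mirror at $o$ with input $\sz$, and let $\kappa$ be its code. Then $\operatorname{in}(t_1)=\sz$ and $\operatorname{out}(t_1)=\kappa\sy$. Let $x_0=R(s_0,n)$. The word $x_0\kappa\sy$ is reduced and begins with $\sz$, so $\rho(x_0)U(\kappa\sy) \subseteq U_{\sz}$. Hence
\[ \rho(x_0)v \otimes v \in C(t_1) \quad \text{whenever } [v] \in U(\kappa\sy). \]
The pairing of this vector with $\zeta$ is nonzero, and its sign depends only on $[v]$. It is constant because $U(\kappa\sy)$ is connected. Define $g_n=\pm\rho(x_0)$ so that
\begin{equation} \label{eqn: sign} B(g_nv \otimes v,\zeta)<0 \quad \text{whenever } [v] \in U(\kappa\sy). \end{equation}
The sign can be computed at the integral vector $v=\rho(\kappa)T_{\sy}e_1$, so $g_n$ is computable.

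Let $v_j$ generate the line $\ell(w_j)$, using the same generator for equal lines. Claim (2) follows from Lemma~\ref{lem: streams}. If $n \in \Hcal$, the same lemma gives $[v_j] \in \rho(u)U_{\se_{f_j}}$, and (3) follows from Lemma~\ref{lem: ping pong}(2).

It remains to prove (1). The walks \eqref{eqn: closed walk} avoid $t_\ast$. By Lemma~\ref{lem: walks}, for suitable signs the group $W_j$ contains
\[ \pm\, g_n\,\rho(x_1\cdots x_{2k-1}) \otimes \rho(x_1\cdots x_{2k}). \]
Both words here are prefixes of $w_j$, so $\xi_j$ is a limit vector by Lemma~\ref{lem: rank one}. The stream begins with $\kappa\sy$. Therefore $\xi_j \in C(t_1)$, and $B(\xi_j,\zeta)<0$ by \eqref{eqn: sign}.

In the same way, the closed walks at $o$ which read $(\sa\sbb)^k$ produce a limit vector $\xi'$ in the cluster of the mirror $\sa \mid \sa$ at $o$. Choose its sign so that $B(\xi',\zeta)<0$. Then $B(\xi_j,\xi')<0$ by Lemma~\ref{lem: negative}, and Proposition~\ref{prop: limit} gives (1).
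\end{proof}

We will combine Theorem~\ref{thm: contact} with the following identity, which holds because $g_n$ is an isometry:
\begin{equation} \label{eqn: square} B(g_nv \otimes v,\ g_nv' \otimes v') = \langle v,v'\rangle^2. \end{equation}

\section{Toric variety bundles} \label{sec: bundles}

\noindent We translate Theorem~\ref{thm: contact} into statements about line bundles. We use repeatedly that an external sum of classes on a product is big, or pseudo-effective, if and only if each summand is.

\subsection{Simplices of line bundles} A homomorphism $\Lambda \colon M \to \Pic Z$ from a lattice, together with a lattice polytope in $M \otimes \R$, determines a toric variety bundle over $Z$; see \cite[Chapter~IV]{Nakayama} and \cite[Section~3.1]{CN}. We only need projective bundles. Let $Z$ be a smooth projective variety and let $\Delta \subseteq M \otimes \R$ be a simplex with vertices $u_0,\ldots,u_k \in M$. Define
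\[ \pi \colon Y(\Lambda,\Delta) = \PP_Z\big(\Lambda(u_0) \oplus \cdots \oplus \Lambda(u_k)\big) \to Z. \]
For $N \in \Pic Z$, put $\widetilde{N}=\OO(1)+\pi^\star N$. For $m \geq 1$ we have
\begin{equation} \label{eqn: sections}
\pi_\star(m\widetilde{N}) = \bigoplus_{m_0+\cdots+m_k=m} \Big(mN+\Lambda\big(\textstyle\sum_i m_iu_i\big)\Big),
\end{equation}
where the $m_i$ are nonnegative. The following is standard, see e.g. \cite[Lemma~2.3.2]{Lazarsfeld}.

\begin{lemma} \label{lem: simplex} The class $\widetilde{N}$ is big if and only if $N+\Lambda(\mu)$ is big for some $\mu \in \Delta$. The same holds with ``pseudo-effective'' in place of ``big''.
\end{lemma}

\begin{proof} We allow $N$ to be a $\Q$-divisor. Let $H$ be ample on $Z$, so that $\pi^\star H+\delta\widetilde{N}$ is ample for small $\delta>0$. If $\widetilde{N}$ is big then some $m\widetilde{N}-\pi^\star H$ has a section, and \eqref{eqn: sections} produces the required $\mu$.

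Conversely, suppose that $N+\Lambda(\mu)$ is big. We may assume that $\mu$ is rational. The classes $\OO(1)-\pi^\star\Lambda(u_i)$ are effective, so $\widetilde{N}-\pi^\star(N+\Lambda(\mu))$ is $\Q$-effective. Hence so is $\widetilde{N}-\epsilon\pi^\star H$ for some $\epsilon>0$. Then $(1+\epsilon\delta)\widetilde{N}$ is the sum of an ample class and an effective class.

Finally, $\widetilde{N}$ is pseudo-effective if and only if $\widetilde{N}+\epsilon\pi^\star H$ is big for all rational $\epsilon>0$. The second claim follows from the first, since $\Delta$ is compact.
\end{proof}

\subsection{Semidefinite matrices} Let $C$ be an elliptic curve and let $A=C^8$. A vector $u \in \Z^8$ defines a homomorphism $u \colon A \to C$. Write $\Sym_8(\Z)$ for the lattice of symmetric integer matrices. By the theorem of the cube there is a unique homomorphism
\[ \Lcal \colon \Sym_8(\Z) \to \Pic A, \qquad \Lcal(uu^{\mathsf{T}})=u^\star\OO_C(0). \]
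Its values are symmetric line bundles.

If $\kfield$ is not algebraic over a finite field then $\Pic^0 C$ has infinite rank \cite{FJ}. In this case, let $P \in \Pic^0 A$ be the external sum of eight $\Z$-linearly independent elements of $\Pic^0 C$. Otherwise put $P=0$.

\begin{lemma} \label{lem: abelian} For a real symmetric matrix $S$, the class $\Lcal(S)$ is big if and only if $S \succ 0$, and pseudo-effective if and only if $S \succeq 0$. If $P \neq 0$, the matrix $S$ is integral, and $\Lcal(S)+mP$ has a nonzero section for some $m \geq 1$, then $S \succ 0$.
\end{lemma}

\begin{proof} A rational matrix $S \succ 0$ is a positive combination of eight matrices $uu^{\mathsf{T}}$ with the $u$ independent. So $\Lcal(S)$ is the pullback of an ample class along an isogeny. Conversely, pseudo-effective classes on $A$ are nef. A vector $w \in \Z^8$ defines a homomorphism $w \colon C \to A$, and $w^\star\Lcal(S)$ has degree $w^{\mathsf{T}}Sw$. The first claim follows.

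Now suppose that $\Lcal(S)+mP$ is the class of an effective divisor $D$. Then $S \succeq 0$. If $S$ is singular, choose a nonzero $w \in \Z^8$ in its kernel. A general translate of $w(C)$ is disjoint from $D$. So the pullback of $\OO_A(D)$ along a general translate of $w$ is trivial. This is a closed condition on the translate, so $w^\star\Lcal(S)+m\,w^\star P=0$. The first term is symmetric of degree zero, hence torsion. The second is not torsion, which is a contradiction.
\end{proof}

\subsection{Bigness} Let
\[ Z = X_1 \times X_2 \times X_3 \times X_4 \times A.\]
This is a smooth projective variety with trivial canonical bundle. Identify $\Z^8$ with $E \oplus E$. For $\mu=(\mu_1,\ldots,\mu_4) \in V^4$, let $q(\mu)$ be the symmetric matrix of the quadratic form
\[ (x,y) \mapsto 2B(\mu_1+\cdots+\mu_4,\ x \otimes y). \]
Define
\[ \Lambda \colon V_\Z^4 \to \Pic Z, \qquad \Lambda(\mu) = \big(\lambda_1(\mu_1),\ldots,\lambda_4(\mu_4),\Lcal(q(\mu))\big). \]
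Let $S_n \in \Sym_8(\Z)$ be the matrix of $(x,y) \mapsto |x-g_ny|^2$, where $|\cdot|$ is the Euclidean norm. It is positive semidefinite, and its kernel consists of the vectors $(g_nv,v)$.

\begin{lemma} \label{lem: alternative} \
\begin{enumerate}
\item If $n \in \Hcal$, there exist $\mu \in \Omega_1 \times \cdots \times \Omega_4$ arbitrarily close to $0$ with $S_n+q(\mu) \succ 0$.
\item If $n \notin \Hcal$, there are no $\mu \in \Ombar_1 \times \cdots \times \Ombar_4$ and $t \in \R$ with $tS_n+q(\mu) \succ 0$.
\end{enumerate}
\end{lemma}

\begin{proof} Let $v_j$ and $\xi_j$ be as in Theorem~\ref{thm: contact}, and suppose that $n \in \Hcal$. By \eqref{eqn: square}, the value of $q(\xi_1,\ldots,\xi_4)$ at $(g_nv,v)$ is $2\sum_j\langle v_j,v\rangle^2$. Since the $v_j$ form a basis, this form is positive definite on $\ker S_n$. Since $\xi_j \in \Ombar_j$, the same is true of $q(\mu)$ for some $\mu \in \prod_j\Omega_j$. Then $S_n+q(\epsilon\mu) \succ 0$ for all small $\epsilon>0$.

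If $n \notin \Hcal$ then the $v_j$ are equal to a single vector $v$. The value of $tS_n+q(\mu)$ at $(g_nv,v)$ is $2\sum_j B(\mu_j,\xi_j) \leq 0$.
\end{proof}

Fix a lattice simplex $\Delta \subseteq V^4$ containing $0$ in its interior, and let $Y_1=Y(\Lambda,\Delta)$. This variety does not depend on $n$. Let $N_n \in \Pic Z$ be the pullback of $\Lcal(S_n)+P$ from $A$, and put $L_n=\widetilde{N}_n \in \Pic Y_1$.

\begin{proposition} \label{prop: big} The line bundle $L_n$ is big if and only if $n \in \Hcal$. If $P \neq 0$ and $n \notin \Hcal$, then no positive power of $L_n$ has a nonzero section.
\end{proposition}

\begin{proof} By Lemmas~\ref{lem: simplex} and~\ref{lem: abelian}, the bundle $L_n$ is big if and only if $S_n+q(\mu) \succ 0$ for some $\mu \in \Delta \cap \prod_j\Omega_j$. Now apply Lemma~\ref{lem: alternative}.

Suppose that $P \neq 0$ and that $mL_n$ has a nonzero section. By \eqref{eqn: sections} and the K\"unneth formula there is $\mu \in V_\Z^4$ such that each $\lambda_j(\mu_j)$ has a nonzero section, and so does $\Lcal(mS_n+q(\mu))+mP$. Then $\mu_j \in \Ombar_j$, and $mS_n+q(\mu) \succ 0$ by Lemma~\ref{lem: abelian}. Hence $n \in \Hcal$.
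\end{proof}

\subsection{Pseudo-effectivity} For $S \in \Sym_8(\Z)$ let $b(S)=\sum_{i,k=1}^4 S_{i,4+k}\,e_i \otimes e_k \in V_\Z$ be its upper right block. Thus $b(ww^{\mathsf{T}})=x \otimes y$ when $w=(x,y)$. Let $Z'=Z \times A$ and define
\[ \Lambda' \colon \Sym_8(\Z) \to \Pic Z', \qquad \Lambda'(S) = \big(\lambda_1(b(S)),\ldots,\lambda_4(b(S)),\Lcal(S),-\Lcal(S)\big). \]
In the affine hyperplane $\{\operatorname{tr} S=1\}$, fix a lattice simplex $\Delta'$ containing the compact set of positive semidefinite matrices. Let $Y_2=Y(\Lambda',\Delta')$, which again does not depend on $n$.

Let $\Gamma_n$ be the $8 \times 4$ matrix of $v \mapsto (g_nv,v)$. Let $N_n' \in \Pic Z'$ be the pullback of $\Lcal(\Gamma_n\Gamma_n^{\mathsf{T}})$ from the last factor, and put $L_n'=\widetilde{N}_n' \in \Pic Y_2$.

\begin{proposition} \label{prop: psef} The line bundle $L_n'$ is pseudo-effective if and only if $n \notin \Hcal$.
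\end{proposition}

\begin{proof} By Lemmas~\ref{lem: simplex} and~\ref{lem: abelian}, it is pseudo-effective if and only if there is a real symmetric matrix $S$ with
\begin{equation} \label{eqn: feasibility}
\operatorname{tr} S=1, \qquad 0 \preceq S \preceq \Gamma_n\Gamma_n^{\mathsf{T}}, \qquad b(S) \in \Ombar_1 \cap \cdots \cap \Ombar_4.
\end{equation}

Suppose that $n \notin \Hcal$. Rescale the common vector $v$ of Theorem~\ref{thm: contact} so that $|\Gamma_nv|=1$. Then $|v| \leq 1$, so $vv^{\mathsf{T}} \preceq \operatorname{Id}$. The matrix $S=\Gamma_nvv^{\mathsf{T}}\Gamma_n^{\mathsf{T}}$ has $b(S)=g_nv \otimes v$, and satisfies \eqref{eqn: feasibility}.

Suppose that $n \in \Hcal$ and that $S$ satisfies \eqref{eqn: feasibility}. The middle condition forces the image of $S$ to lie in the image of $\Gamma_n$. So $S=\sum_k (\Gamma_ny_k)(\Gamma_ny_k)^{\mathsf{T}}$ for some vectors $y_k$, and $b(S)=\sum_k g_ny_k \otimes y_k$. By Theorem~\ref{thm: contact}(1) and \eqref{eqn: square},
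\[ 0 \geq B(b(S),\xi_j) = \sum_k \langle y_k,v_j\rangle^2 \]
for every $j$. Since the $v_j$ form a basis, all the $y_k$ vanish. This contradicts $\operatorname{tr} S=1$.
\end{proof}

\subsection{Main results}

\begin{theorem}[Theorem~\ref{thm: A}] \label{thm: main} The variety $Y=Y_1 \times Y_2$ admits a homomorphism $L \colon \Z^r \to \Pic Y$ with the properties stated in Theorem~\ref{thm: A}.
\end{theorem}

\begin{proof} Fix ample line bundles $D_1$ on $Y_1$ and $D_2$ on $Y_2$, and consider the external sums $(L_n,D_2)$ and $(D_1,L_n')$. They are integer combinations of a fixed finite list of line bundles on $Y$, and we let $L$ send the basis vectors to this list. The coefficients are constants or entries of $S_n$ and $\Gamma_n\Gamma_n^{\mathsf{T}}$, so they are computable from $n$.

Propositions~\ref{prop: big} and~\ref{prop: psef} now give all three claims for the set $\Hcal$. For a general recursively enumerable set $\mathcal{S}$, precompose with a computable map under which $\mathcal{S}$ is the preimage of $\Hcal$.
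\end{proof}

\begin{corollary} \label{cor: no bound} Suppose that $\kfield$ is not algebraic over a finite field. There is no computable function $f \colon \Z^r \to \N$ such that, whenever $L(d)$ is big, we have $H^0(Y,mL(d)) \neq 0$ for some $1 \leq m \leq f(d)$.
\end{corollary}

\begin{proof} The variety $Y$ and the homomorphism $L$ are defined over a finitely generated field, so $h^0(Y,mL(d))$ can be computed using Gr\"obner bases. Given $f$, we could decide whether $n \in \Hcal$ by computing $h^0(Y,mL(d(n)))$ for $1 \leq m \leq f(d(n))$.
\end{proof}

For the last result, fix a basis $u_1,\ldots,u_{65}$ of $V_\Z^4 \oplus \Z$ and put $u_0=-(u_1+\cdots+u_{65})$. Let $\Delta''$ be the simplex with these vertices, and define
\[ \Lambda_n \colon V_\Z^4 \oplus \Z \to \Pic Z, \qquad \Lambda_n(\mu,t)=\Lambda(\mu)+tN_n. \]
The line bundles $\Lambda_n(u_i)$ belong to a fixed finitely generated subgroup of $\Pic Z$, and are computable from $n$.

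\begin{theorem}[Theorem~\ref{thm: B}] \label{thm: anticanonical} The projective bundle $Y(\Lambda_n,\Delta'')$ has big anticanonical bundle if and only if $n \in \Hcal$.
\end{theorem}

\begin{proof} We have $K_Z=0$ and $\sum_i\Lambda_n(u_i)=0$, so the anticanonical bundle is $\OO(66)$. The simplex $\Delta''$ is a neighbourhood of the origin. So by Lemmas~\ref{lem: simplex} and~\ref{lem: abelian}, the bundle $\OO(1)$ is big if and only if $tS_n+q(\mu) \succ 0$ for some $\mu \in \prod_j\Omega_j$ and $t \in \R$. By Lemma~\ref{lem: alternative} this holds exactly when $n \in \Hcal$.
\end{proof}

\begin{remark} The dimension of $X_j$ is the number of edges in its graph, which is very large. We do not know the smallest dimension in which the pseudo-effective cone can fail to be recursive.
\end{remark}

\end{document}
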